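# The Reconstruction Conjecture holds for graphs without near-twins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kelly–Ulam Reconstruction Conjecture for every finite graph of maximum degree Δ in which any two neighbourhoods differ in at least C log Δ vertices, where C is an absolute constant. With C depending on ε, connected graphs of this kind are determined even by their induced subgraphs on εn vertices. We also prove the conjecture for all graphs with minimum degree at least 2 and girth at least C log log Δ. The main tool is a vertex analogue of the Lovász–Müller theorem on edge reconstruction.

## 1. Introduction

The *k-deck* of an n-vertex graph G is the multiset of isomorphism types of its k-vertex induced subgraphs. The graph is *reconstructible* if its (n−1)-deck determines it up to isomorphism. The Reconstruction Conjecture says that every finite graph with n ≥ 3 is reconstructible. Kelly [13] further conjectured that, for each fixed ℓ, all sufficiently large graphs are determined by their (n−ℓ)-decks.

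Bowler, Erde, Heinig, Lehner and Pitz showed that the infinite analogue fails even for bounded degree, both for trees [6] and for one-ended graphs [7]. This paper concerns the finite conjecture behind their work. From now on graphs are finite and simple, and log means log₂.

### Previous results

The conjecture is known for special families, including disconnected graphs, trees, regular graphs, outerplanar graphs, maximal planar graphs and graphs with at most 13 vertices; see [4, 8]. It holds for almost all graphs, by Müller [17] and Bollobás [3]. Their arguments, and the related criteria of Farhadian [9], rely on subgraphs that can be identified uniquely in G. In the opposite direction, Ivanov [12] recently showed that non-isomorphic graphs can share an arbitrarily large fraction of their decks.

For smaller subgraphs, trees are determined by their (8/9+o(1))n-decks [10]. However, Nýdl [20] showed that for no q < 1 are all large graphs determined by their ⌊qn⌋-decks. See [14] for a survey.

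The weaker *edge* reconstruction conjecture is known under purely numerical hypotheses. Improving a theorem of Lovász [16], Müller [18] proved it for graphs with more than n log n edges. Caunter and Nash-Williams showed that average degree 2 log Δ + O(1) suffices; see [4]. I know of no comparable theorem for vertex reconstruction. We prove one here.

### New results

Call distinct vertices x, y **d-twins** if |N(x) △ N(y)| < d.

**Theorem 1.** For every ε ∈ (0,1) there is a constant C with the following property. Let G be a connected graph with n vertices and maximum degree Δ ≥ 2, and put d = C log Δ. If at most n/d vertices of G have a d-twin, then G is determined by its ⌊εn⌋-deck.

The (n−1)-deck determines all smaller decks, and disconnected graphs with n ≥ 3 are reconstructible [13]. Taking ε = 1/2 therefore gives the following.

**Corollary 2.** There is an absolute constant C₀ such that a graph with n ≥ 3 vertices and maximum degree Δ ≥ 2 is reconstructible whenever

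$$|N(x)\,\triangle\,N(y)|\ \ge\ C_0\log\Delta\qquad\text{for all distinct }x,y.$$

More generally, in any counterexample to the Reconstruction Conjecture, more than n/d vertices have a d-twin, where d = C₀ log Δ.

For example, suppose that any two vertices have at most t common neighbours and that the minimum degree is at least t + C₀ log Δ. Then the graph is reconstructible. With t = 1 this applies to C₄-free graphs. With t = 2 it applies to subgraphs of hypercubes and to unit-distance graphs in the plane. The condition does not involve n, so it covers arbitrarily large graphs of bounded degree. It requires neither regularity nor asymmetry.

The next theorem reaches graphs of small degree, including subcubic graphs.

**Theorem 3.** For every ε ∈ (0,1) there is a constant C with the following property. Let Δ ≥ 4, and let G be a connected graph with minimum degree at least 2, maximum degree at most Δ, and girth at least C log log Δ. Then G is reconstructible. If its minimum degree is at least 3, then it is determined by its ⌊εn⌋-deck.

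A set W ⊆ V(G) is **locating** if the sets N(x) ∩ W, for x ∉ W, are pairwise distinct. The simplest form of our method gives an explicit criterion.

**Theorem 4.** If an n-vertex graph has a locating set of size s, and n > s(1 + 4 log n) + 4, then it is reconstructible.

Here G[W] may have exponentially many copies in G, and the other copies need not be locating. Applied to line graphs, Theorem 4 recovers Müller's theorem for connected graphs up to a constant factor (Section 6).

### Method

We count the extensions of all embeddings of G[W] into G and into a rival graph H, with opposite signs. These counts form a polynomial that is a nonzero integer at 1. Equality of the decks forces it to vanish to high order at 0. We show that this requires very many embeddings (Section 3), and then construct a locating set with few embeddings (Section 4).

Several ingredients have precedents. Lemma 6 is the inclusion–exclusion argument of Lovász, Müller and Nash-Williams [16, 18, 19] in abstract form; compare [1]. Bounds on the order of a zero of a polynomial [5] have been used to reconstruct sequences [15] and degree sequences [10]. Distinguishing vertices by a random set goes back at least to Babai [2].

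## 2. Three elementary lemmas

An *embedding* is an isomorphism onto an induced subgraph. We write emb(F,K) for the number of embeddings of F into K.

**Lemma 5 (Kelly).** Let G and H have the same k-deck, where 1 ≤ k ≤ |V(G)|, and let j ≤ k. Fix any condition on the equalities and adjacencies among the entries of a j-tuple of vertices. Then G and H have equally many j-tuples satisfying it.

*Proof.* The size of the deck determines n. An induced subgraph on i ≤ k vertices lies in exactly $\binom{n-i}{k-i}$ members of the deck. So the deck determines the number of induced copies of each graph on at most k vertices, and these numbers determine the count. ∎

**Lemma 6.** Give real weights to the elements of a set of size M, and write μ(A) for the total weight of a subset A. Let $(A_i)_{i\in I}$ be finitely many subsets with $\mu(\bigcap_{i\in I}A_i)\ne0$. Then some E ⊆ I with |E| ≤ log M satisfies $\mu(\bigcap_{i\in E}A_i)\ne0$.

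*Proof.* Write $A_E=\bigcap_{i\in E}A_i$, and choose E minimal with $\mu(A_E)\neq0$. For J ⊆ E, consider the elements that lie in $A_i$ for every i ∈ J and for no i ∈ E∖J. By inclusion–exclusion and minimality, their total weight is

$$\sum_{J\subseteq L\subseteq E}(-1)^{|L\setminus J|}\mu(A_L)=\pm\mu(A_E)\ne0 .$$

This gives $2^{|E|}$ disjoint nonempty sets. ∎

**Lemma 7.** Suppose G is connected and every vertex is within distance R of a set X. Then there is W ⊇ X with G[W] connected and |W| ≤ (2R+1)|X|. If K has n vertices and maximum degree at most Δ, where Δ ≥ 1, then $\operatorname{emb}(G[W],K)\le n\Delta^{|W|}$.

*Proof.* Assign to each vertex a nearest member of X. Adjacent vertices are assigned members at distance at most 2R+1. Hence joining the members of X at distance at most 2R+1 gives a connected auxiliary graph. Take a spanning tree of it, and add to X a shortest path for each tree edge. For the last assertion, embed the vertices one at a time along a spanning tree of G[W]. ∎

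## 3. Locating sets in a counterexample have many embeddings

**Proposition 8.** Let G and H be non-isomorphic n-vertex graphs with the same k-deck, where 1 ≤ k ≤ n−1. Let W be a locating set of G, and put

$$M=\operatorname{emb}(G[W],G)+\operatorname{emb}(G[W],H),\qquad \lambda=\frac{|W|+\log M}{n}.$$

(a) If k = n−1, then n − |W| ≤ 4 log M.

(b) In general, $k\le C_1\lambda^{1/4}n$ for an absolute constant C₁.

Theorem 4 follows from (a), since $M\le 2n^{|W|}$.

### The polynomial

Let U = V(G)∖W. Let 𝓕 be the disjoint union of the sets of embeddings of G[W] into G and into H. Give f ∈ 𝓕 the sign σ(f) = 1 if its target is G, and σ(f) = −1 if its target is H.

For x ∈ U, let $C_x(f)$ be the set of target vertices y ∉ f(W) such that

$$N(y)\cap f(W)=f(N(x)\cap W).$$

Put $c_x(f)=|C_x(f)|$. Since W is locating, the sets $C_x(f)$ are pairwise disjoint. Thus

$$\sum_{x\in U}\bigl(c_x(f)-1\bigr)\le0. \tag{1}$$

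Let B ⊆ U, and let E be a set of unordered pairs from B. Define $a_f(B,E)$ to be the number of maps g on B such that

- $g(x)\in C_x(f)$ for every x ∈ B, and
- for every {x,y} ∈ E, the vertices g(x), g(y) are adjacent if and only if x, y are.

Put $\mu(B,E)=\sum_f\sigma(f)a_f(B,E)$. A pair (f,g) is a tuple of vertices indexed by W ∪ B, subject only to conditions on equalities and adjacencies. Lemma 5 therefore gives

$$\mu(B,E)=0\qquad\text{whenever }|W|+|B|\le k. \tag{2}$$

If B = U and E contains all pairs, then the pairs (f,g) are exactly the isomorphisms from G to the target. In this case μ(U,E) = |Aut G| ≠ 0.

By (1), an embedding f can contribute to μ(U,E), for any E, only if $c_x(f)=1$ for every x ∈ U. Such an f has only one candidate for g. Apply Lemma 6 to these embeddings with weights σ, taking for each pair {x,y} the subset on which its adjacency condition holds. We obtain a set E of pairs with

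$$|E|\le\log M,\qquad \mu(U,E)\ne0 .$$

Fix this E. Let X be the set of vertices in its pairs, and put

$$m=|X|\le2\log M,\qquad Y=U\setminus X,\qquad a_f=a_f(X,E)\le\prod_{x\in X}c_x(f).$$

Define

$$\Phi(t)=\sum_{f\in\mathcal F}\sigma(f)\,a_f\prod_{x\in Y}\bigl(1-t+t\,c_x(f)\bigr). \tag{3}$$

For B ⊆ Y we have $a_f(X\cup B,E)=a_f\prod_{x\in B}c_x(f)$. Expanding (3) therefore gives

$$\Phi(t)=\sum_{B\subseteq Y}\mu(X\cup B,E)\,t^{|B|}(1-t)^{|Y|-|B|}. \tag{4}$$

In particular, Φ(1) = μ(U,E) is a nonzero integer.

### Proof of Proposition 8(a)

By (2), only the term B = Y survives in (4). Hence $|\Phi(\sqrt2)|\ge2^{|Y|/2}$.

Put γ = 1+√2. Every integer c ≥ 0 satisfies

$$c\le\bigl|1+\sqrt2\,(c-1)\bigr|\le\gamma^{\,c-1}.$$

The second inequality is an equality for c = 0, and is Bernoulli's inequality for c ≥ 1. So at t = √2, the term of (3) belonging to f has absolute value at most $\prod_{x\in U}\gamma^{c_x(f)-1}$. By (1), this is at most 1.

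Therefore $2^{|Y|/2}\le M$, and n − |W| = m + |Y| ≤ 4 log M. ∎

### Proof of Proposition 8(b)

We need an estimate for complex t.

**Lemma 9.** If Re t ≥ 0 and |1−t²| ≤ 1, then |1−t| ≤ 1, and $|1+yt|\,|1-t|^y\le1$ for every integer y ≥ 1.

*Proof.* We have |1−t| ≤ |1+t|, and their product is at most 1. So |1−t| ≤ 1. The case t = 1 is clear. Otherwise put a = 1 − |1−t|² ∈ [0,1). Since 2 Re t = a + |t|²,

$$|1+yt|^2=1+ya+y(y+1)|t|^2 .$$

The hypothesis says that $|1+t|^2\le(1-a)^{-1}$, that is, $2|t|^2\le\sum_{i\ge2}a^i$. As $\binom{y+i-1}{i}$ is nondecreasing in i,

$$|1+yt|^2\le1+ya+\binom{y+1}{2}\sum_{i\ge2}a^i\le\sum_{i\ge0}\binom{y+i-1}{i}a^i=(1-a)^{-y}.\qquad ∎$$

We may assume λ ≤ 1/10, since otherwise (b) is trivial. Note that |W| + m ≤ 2λn. Put ν = k − |W| − m + 1. If ν ≤ 0, then k ≤ 2λn and we are done. Otherwise, by (2) and (4), $t^\nu$ divides Φ.

Let $A=\sum_f a_f$. By the AM–GM inequality, $a_f\le(n/m)^m$, which we read as 1 if m = 0. Hence

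$$\ln A\le\lambda n+2\lambda n\ln\frac1{2\lambda}=O(\lambda^{3/4}n). \tag{5}$$

If $a_f\ne0$, then $c_x(f)\ge1$ for every x ∈ X. By (1), such an f satisfies

$$\sum_{x\in Y}\bigl(c_x(f)-1\bigr)\le0.$$

In its product in (3), each factor 1+yt with y ≥ 1 can therefore be grouped with y factors equal to 1−t, using no factor twice. The remaining factors equal 1 or 1−t. Lemma 9 gives

$$|\Phi(t)|\le A\qquad\text{if }\operatorname{Re}t\ge0\text{ and }|1-t^2|\le1. \tag{6}$$

Next, $\sum_{x\in Y}|c_x(f)-1|\le2n$, so $|\Phi(t)|\le Ae^{2n|t|}$ for all complex t. Apply the maximum principle to $\Phi(t)/t^\nu$ on the disc |t| ≤ ν/(2n). On that disc we obtain $|\Phi(t)|\le A(2en|t|/\nu)^\nu$. In particular,

$$|\Phi(t)|\le Ae^{-\nu}\qquad\text{if }|t|\le\rho:=\frac{\nu}{2e^2n}. \tag{7}$$

Let $\Psi(w)=\Phi(\sqrt{1-w})$, using the principal square root. This function is holomorphic in the unit disc and continuous on its closure. By (6), |Ψ| ≤ A there. If $w=e^{i\theta}$ with |θ| ≤ ρ², then |1−w| ≤ ρ², so (7) applies. Jensen's inequality for holomorphic functions gives

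$$0\le\ln|\Phi(1)|=\ln|\Psi(0)|\le\frac1{2\pi}\int_{-\pi}^{\pi}\ln|\Psi(e^{i\theta})|\,d\theta\le\ln A-\frac{\nu\rho^2}{\pi}.$$

Thus ν³ ≤ 4πe⁴n² ln A. By (5), $\nu=O(\lambda^{1/4}n)$. Since k ≤ ν + 2λn, part (b) follows. ∎

## 4. A locating set with few embeddings

The obvious bound on log emb(G[W],K) charges log n, or log Δ, to each vertex of W. We construct W so that all but O(n/d) of its vertices cost only O(log d) on average.

**Proposition 10.** There are absolute constants d₀ and C₂ with the following property. Let d ≥ d₀. Let G be connected, with n ≥ 2 vertices and maximum degree at most Δ. Suppose that at most n/d vertices have a d-twin. Then d ≤ n, and G has a locating set W such that

$$|W|+\log\operatorname{emb}(G[W],K)\le C_2\,n\,\frac{\log\Delta+(\log d)^2}{d}$$

for every n-vertex graph K of maximum degree at most Δ.

*Proof.* Some vertex has no d-twin, so d ≤ n.

For X ⊆ V(G), partition all of V(G) into *X-classes* according to the value of N(x) ∩ X. Enlarging X refines this partition.

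**Step 1: make all balanced splits.** Start with S₁ = ∅. Whenever there are an S₁-class Q and a vertex w such that both Q ∩ N(w) and Q∖N(w) have at least d elements, add w to S₁.

Consider the sum of max(|Q|−d, 0) over all classes Q. It is initially at most n. Refinement never increases it, and each addition lowers it by at least d. So the process stops with |S₁| ≤ n/d.

Call an S₁-class *large* if it has at least 2d elements. For a large class Q and any vertex w, exactly one of Q ∩ N(w) and Q∖N(w) has fewer than d elements. Call it the *minority* of w in Q. For x ∈ Q, let D(x) be the set of vertices w whose minority in Q contains x. Then

$$\text{if }X\supseteq S_1\text{ meets }D(x),\text{ the }X\text{-class of }x\text{ has fewer than }d\text{ elements.} \tag{8}$$

For x, y ∈ Q we have N(x) △ N(y) = D(x) △ D(y). So any two vertices of Q whose sets D have size less than d/2 are d-twins.

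Let S₂ consist of all vertices that have a d-twin, together with all vertices x in large classes with |D(x)| < d/2. Each large class contributes at most one vertex without a d-twin. Hence |S₂| ≤ 2n/d. Let B be the set of vertices that lie in large classes but not in S₂.

**Step 2: sample.** Put p = 16(ln d)/d and h = 4 ln d. Take d₀ large enough that p ≤ 1/6. Choose independent random sets P and P′, each containing every vertex independently with probability p. Let

$$S_3=\{x\in B:\ |D(x)\cap P|<h\}.$$

For x ∈ B, the mean of |D(x) ∩ P| is at least 2h. By Chernoff's bound, x ∈ S₃ with probability at most $e^{-h/4}=1/d$.

Every x ∉ S₂ ∪ S₃ has an (S₁ ∪ P)-class of size less than 2d: either its S₁-class is not large, or (8) applies. Let S₄ consist of those x ∉ S₂ ∪ S₃ that are not alone in their (S₁ ∪ P ∪ P′)-class. A vertex outside S₂ has no d-twin. So, given P, each vertex lies in S₄ with probability at most $2d(1-p)^d\le1/d$.

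By Markov's inequality, we can fix P and P′ so that

$$|S_3|+|S_4|\le6n/d,\qquad |P|+|P'|\le6pn .$$

**Step 3: order the sample.** Call a vertex of P *active* if it lies in B∖S₃, and *inactive* otherwise. Form a digraph on P with arcs from each active x to all vertices of D(x) ∩ P. Loops are allowed.

Consider the strong components that contain an active vertex and have no outgoing arc. Each has at least h vertices. Choose one vertex from each, forming a set S₅. Then |S₅| ≤ |P|/h ≤ 24n/d.

Every vertex of P has a directed path, possibly of length zero, to S₅ or to an inactive vertex. Order P by increasing length of a shortest such path. Every active x ∉ S₅ is then preceded by a member of D(x).

**Step 4: define W.** Let Z be a maximal set of vertices at pairwise distance at least 3 in G. Vertices of degree less than d/2 are pairwise d-twins, so there are at most max(1, n/d) = n/d of them. The other members of Z have disjoint neighbourhoods of size at least d/2. Thus |Z| ≤ 3n/d.

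Every vertex is within distance 2 of Z. By Lemma 7, there is a set

$$S\supseteq Z\cup S_1\cup\dots\cup S_5$$

with G[S] connected and |S| ≤ 180n/d. Put W = S ∪ P ∪ P′. Every vertex outside S is alone in its W-class, so W is locating. Also |W| = O(n(log d)/d).

List W∖S as $t_1,\dots,t_q$, starting with P∖S in the order of Step 3. Here q ≤ 6pn. Put $X_i=S\cup\{t_1,\dots,t_{i-1}\}$. We claim that

$$\text{the }X_i\text{-class of }t_i\text{ has fewer than }2d\text{ elements.} \tag{9}$$

There are three cases.

- If $t_i\in P$ is active, then $X_i$ meets $D(t_i)$ by Step 3, and (8) applies.
- If $t_i\in P$ is inactive, then its S₁-class is not large, because $t_i\notin S_2\cup S_3$.
- If $t_i\notin P$, then $X_i\supseteq S_1\cup P$, and Step 2 applies.

**Step 5: count embeddings.** By Lemma 7, G[S] has at most $n\Delta^{|S|}$ embeddings into K. Fix one of them. We bound its number of extensions to G[W], and may assume q ≥ 1.

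For an extension f, put

$$L_i(f)=\{y\in V(K):\ N(y)\cap f(X_i)=f(N(t_i)\cap X_i)\}.$$

This set contains $f(t_i)$ and depends only on the restriction of f to $X_i$.

If $y\in L_i(f)\cap L_j(f)$ with i < j, then $t_j$ lies in the $X_i$-class of $t_i$. Taking i least and using (9), we see that each y lies in fewer than 2d of these sets. Hence $\sum_i|L_i(f)|\le2dn$, and by AM–GM,

$$\prod_{i=1}^q|L_i(f)|\le(2dn/q)^q.$$

Now choose the images of $t_1,t_2,\dots$ successively, each uniformly from its set $L_i$. Stop if that set is empty or the map ceases to be injective. Every extension f is produced with probability $\prod_i|L_i(f)|^{-1}$. So there are at most $(2dn/q)^q$ extensions.

The function q log(2dn/q) is increasing for 0 < q ≤ n. Consequently

$$\log\operatorname{emb}(G[W],K)\le\log n+\frac{180n}{d}\log\Delta+6pn\log\frac{d}{3p}.$$

The first term is at most n(log d)/d, since n ≥ d. The last is O(n(log d)²/d). ∎

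### Proof of Theorem 1

Take C large in terms of ε. By Proposition 10, n ≥ d ≥ C. Thus k = ⌊εn⌋ satisfies k ≥ εn/2 ≥ 1. Suppose that H has the same k-deck as G and is not isomorphic to G.

If k ≥ Δ+2, then H has maximum degree at most Δ, by Lemma 5. Otherwise n < (Δ+2)/ε. In either case, both graphs have maximum degree at most Δ′ = (Δ+2)/ε.

Apply Proposition 10 with the degree bound Δ′, and with K = G and K = H. For the resulting locating set, the parameter λ of Proposition 8 satisfies

$$\lambda\le\frac1n+C_2\frac{\log\Delta'+(\log d)^2}{d}\le\frac1C+C_2\,\frac{2+\log(1/\varepsilon)+(\log C)^2}{C}.$$

The right side does not depend on G and tends to 0 as C → ∞. For large C we therefore have $C_1\lambda^{1/4}<\varepsilon/2$. This contradicts Proposition 8(b). ∎

## 5. Large girth: proof of Theorem 3

Suppose first that G contains a path a, v, b of three vertices of degree 2. A graph H with the same (n−1)-deck has the same degree sequence (see [4]). So H arises from G−v by adding a vertex of degree 2. That vertex must be adjacent to a and b, which have degree 1 in G−v. Hence H ≅ G.

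It remains to show that if G has no such path, then it is determined by its k-deck, where k = ⌊εn⌋. This includes the case of minimum degree at least 3.

Let g be the girth, and put r = ⌊(g−5)/12⌋ and R = 3r+1. Then g > 4R. By taking C large, we ensure that r ≥ 4 log log Δ and that r is as large as we wish in terms of ε.

**Choosing W.** Among any three consecutive vertices of a path, one has degree at least 3. So for every edge xy, there are at least $2^r$ paths of length R that begin with x, y. By the girth condition, all paths of length R from x have distinct ends. In particular, $n\ge2^r\Delta(G)$, where Δ(G) is the actual maximum degree.

Select each vertex independently with probability $p=2^{-r/2}$. At each vertex x, fix two incident edges. For each of the two, if no path of length R starting from x along that edge ends at a selected vertex, add the end of one such path. The resulting set W₀ has expected size at most

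$$pn+2ne^{-1/p}\le3pn.$$

Fix an outcome with |W₀| ≤ 3pn. Every vertex x is now the midpoint of a path of length 2R with ends $a_x,b_x\in W_0$. By Lemma 7, there is W ⊇ W₀ with G[W] connected and |W| ≤ 3(2R+1)pn.

**Comparing with H.** Suppose that H has the same k-deck as G and is not isomorphic to G. For large r we have k ≥ max(4R, Δ(G)+2). By Lemma 5, H has maximum degree at most Δ and no cycle of length at most 4R. So in both graphs, any two vertices are joined by at most one path of length 2R.

As in Section 3, let 𝓕 be the signed set of embeddings of G[W] into G and H. Its size M is at most $2n\Delta^{|W|}$. For f ∈ 𝓕 and x ∈ V(G), let $\hat f(x)$ be the midpoint of the path of length 2R from $f(a_x)$ to $f(b_x)$, if that path exists.

For each pair {x,y} of vertices of G, let $A_{xy}$ be the set of f for which $\hat f(x)$ and $\hat f(y)$ exist, are distinct, and are adjacent exactly when x and y are. If f lies in every $A_{xy}$, then $\hat f$ is an isomorphism, so the target of f is G. The inclusion of G[W] in G does lie in every $A_{xy}$. Hence the intersection of all these sets has positive weight.

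By Lemma 6, some intersection of at most log M of them has nonzero weight. Membership in this intersection is witnessed by f together with at most 2 log M paths of length 2R. These paths are unique when they exist. So the weight is the difference, between G and H, of the number of tuples of length at most |W| + 4R log M satisfying a fixed condition on equalities and adjacencies. Lemma 5 forces

$$k<|W|+4R\log M\le|W|(1+4R\log\Delta)+4R\log(2n).$$

We have $\log\Delta\le2^{r/4}$ and $n\ge2^r$. The right side is therefore $O(r^22^{-r/4}n)$, which is less than k for large r. This contradiction proves the theorem. ∎

## 6. Relation to edge reconstruction, and what remains

Let F be a connected graph with v vertices and m ≥ 4 edges. By Hemminger's theorem [11], F is edge-reconstructible if and only if its line graph L(F) is reconstructible.

Choose three edges at each vertex of F, or all its edges if it has fewer than three. The chosen edges form a locating set of L(F). Indeed, let e and e′ be distinct unchosen edges, and let u be an end of e that is not on e′. At most two of the three edges chosen at u meet e′, so one of them distinguishes e from e′.

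Theorem 4 now shows that F is edge-reconstructible when m > 3v(1 + 4 log m) + 4. This is Müller's theorem up to a constant factor. Replacing log n by o(log n) in Theorem 4 would therefore improve the order of magnitude in Müller's bound.

The full Reconstruction Conjecture remains open. The proof of Proposition 8 also works for digraphs, if one records in- and out-neighbourhoods in W, and reconstruction fails for digraphs [21]. The remaining case, in which many vertices have near-twins, must therefore use something specific to undirected graphs.
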